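# Elkies's theorem for all Shimura curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every real algebraic point of every Shimura curve has infinitely many supersingular primes. This covers all ℚ-curves, and all quaternionic abelian surfaces and Mumford fourfolds over number fields with a real place. For elliptic curves, a single supersingular prime of degree one can replace the real place. It follows that over any number field, 100% of elliptic curves have infinitely many supersingular primes. Over ℚ, we show unconditionally that the number of supersingular primes up to $x$ exceeds every power of $\log\log x$.

## 1. Introduction

### Previous results

Elkies [E1, E2] proved that an elliptic curve over a number field with a real place has infinitely many supersingular primes. The same is expected for points of any Shimura curve (see [C1, §1.3]). This was known only for certain curves of genus zero, with further conditions on the point:

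- $X_0(p)/w_p$ for some small $p$ (Jao [J2]);
- quaternionic curves of discriminant 6 (Jao [J1], Baba–Granath [BG], Chen [C2]) and of discriminants 21 and 33 (Sadykov [Sa]);
- a family of genus 4 curves with an automorphism of order 5 (Li–Mantovan–Pries–Tang [LMPT]);
- Mumford families attached to eight cubic fields, and some related Kuga–Satake families (Chen [C1]).

For non-CM elliptic curves with $\mathbb Q(j)$ totally imaginary, only special examples such as those of [J2] were known.

For $E/\mathbb Q$, let $\pi_E(x)$ count the supersingular primes up to $x$, and write $\log_k$ for the $k$-fold logarithm. The best bound valid for all large $x$ was $\pi_E(x)\gg\log_3x/(\log_4x)^{1+\varepsilon}$, due to Fouvry and Murty [FM]. Under GRH, Elkies and Murty obtained $\pi_E(x)\gg\log_2x$ (see [FM]).

### New results

Let $F$ be a totally real field, embedded in $\mathbb R$ by a place $\tau$, and let $\overline{\mathbb Q}\subset\mathbb C$. Let $B$ be a quaternion algebra over $F$, split at $\tau$ and ramified at the other real places. Let $G=B^\times/F^\times$, viewed as an algebraic group, and let $\mathbb A_f$ be the finite adeles of $F$. The Shimura curves $X_U$, for compact open $U\subset G(\mathbb A_f)$, have canonical models over $F$. Their limit $X$ satisfies
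$$X(\mathbb C)=G(F)\backslash\big((\mathbb C\smallsetminus\mathbb R)\times G(\mathbb A_f)\big).$$
The right action of $G(\mathbb A_f)$ is defined over $F$, and its orbits are the Hecke orbits. Congruence of points of $X_U$ at a place makes sense outside finitely many primes. "Infinitely many places" always means places above infinitely many rational primes.

**Theorem 1.** *Let $x\in X(\overline{\mathbb Q})$. Suppose that the complex conjugate of $x$ lies in the Hecke orbit of $x$; this holds if the image of $x$ in some $X_U$ is real. Then, at each level, there are infinitely many primes $\mathfrak p$ of $F$ such that $x$ is congruent, at a place above $\mathfrak p$, to a CM point whose CM field is inert at $\mathfrak p$.*

Such CM points have supersingular reduction [Ca, §11], so $x$ has infinitely many supersingular primes. There is no condition on $F$, $B$, the level, the genus or the bad reduction. Points with a real place above another place of $F$ are also covered, since the conjugate curve is again a Shimura curve [DN].

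**Corollary 2.** *Let $A/\overline{\mathbb Q}$ be an abelian variety whose Mumford–Tate domain has dimension one, and which is isogenous to its complex conjugate. Then $A$ has basic reduction at infinitely many places. If its Hodge group is semisimple, these reductions are supersingular.*

*In particular, every $\mathbb Q$-curve has infinitely many supersingular primes. So does every abelian surface with quaternionic multiplication, and every Mumford fourfold, over a number field with a real place.*

**Theorem 3.** *Let $E$ be an elliptic curve over any number field $K$. Suppose $E$ has good supersingular reduction at one place with completion $\mathbb Q_p$, where $p\ge5$. Then $E$ has infinitely many supersingular primes.*

*Consequently, the pairs $(a,b)\in\mathcal O_K^2$ for which $y^2=x^3+ax+b$ has infinitely many supersingular primes have density one.*

For example, the theorem applies to $y^2=x^3+(2+i)x+1$ over $\mathbb Q(i)$, using the prime $2+i$.

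**Theorem 4.** *There is an absolute constant $c>0$ such that, for every $E/\mathbb Q$ and all $x\ge x_0(E)$,*
$$\pi_E(x)\ge\exp\!\left(\frac{c\,\log_2x}{(\log_3x)^2}\right).$$

We make no claim about points satisfying neither the hypothesis of Theorem 1 nor that of Theorem 3.

### Method

The strategy is that of Charles [Ch]. He intersects a given point with Hecke translates of a second point, which is a CM point in his Corollary 1.2. He then chooses the translate so that a given finite set of places cannot account for the global intersection number.

His height formula does not distinguish ordinary from supersingular primes. We replace it by Hilbert reciprocity, a mod 2 intersection formula to which ordinary primes do not contribute. The use of reciprocity and a real sign is due to Elkies. Equidistribution along real geodesics appears in [J1, LMPT, C1].

The main new point is that a suitable Hecke translate makes the unwanted local terms vanish exactly. No analysis of bad fibres is then needed. The Mordell–Weil theorem removes the restriction on the genus.

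## 2. Coordinates at one place

We use two properties of the canonical model: Shimura's reciprocity law at CM points, and the formula $[\zeta,h]\mapsto[\bar\zeta,h]$ for complex conjugation [Sh, MS]. If $B=M_2(\mathbb Q)$, then $X$ parametrizes elliptic curves up to isogeny, with a basis $\eta$ of the rational adelic Tate module up to scalars. Hilbert symbols take values in $\mathbb F_2$.

Theorems 1 and 3 are clear for CM points, so assume $x$ is not CM. We treat two cases together.

**Case ∞** (Theorem 1). Put $v=\tau$, $\mathbb A^v=\mathbb A_f$, $X^v=X$ and $B'=B$.

Write $x=[\zeta,h]$. By hypothesis, $c\zeta=\bar\zeta$ for some $c\in B^\times$. Since $c$ interchanges $\zeta$ and $\bar\zeta$, it is an involution in $G(F)$. Thus $\delta=c^2$ lies in $F^\times$. It is positive at $\tau$ and negative at the other real places.

If $\delta$ is a square, then $B=M_2(\mathbb Q)$, and $c$ is conjugate in $G(\mathbb Q)$ to $\mathrm{diag}(1,-1)$. So $x$ is isogenous to a curve with real $j$-invariant, and Theorem 1 follows from [E2] and Deuring's lifting theorem. We therefore assume that $\delta$ is not a square.

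**Case p** (Theorem 3). Here $F=\mathbb Q$, $B=M_2(\mathbb Q)$ and $x=(E,\eta)$. Put $v=p$, and fix $\overline{\mathbb Q}\to\overline{\mathbb Q}_p$ inducing the given place. Let $\mathbb A^v$ be the finite adeles away from $p$, and put $X^v=X/\mathrm{PGL}_2(\mathbb Z_p)$.

Let $\bar E/\mathbb F_p$ be the reduction, and let $B'=\mathrm{End}^0(\bar E_{\overline{\mathbb F}_p})$. The basis $\eta$ identifies $B'\otimes\mathbb A^v$ with $B\otimes\mathbb A^v$. Let $c\in B'$ be the Frobenius, so that $\delta=c^2=-p$.

In both cases, let $k=F(c)$ and let $H$ be the torus $k^\times/F^\times$.

**Proposition 5.** *There is $s\in B'$ anticommuting with $c$ such that $d=s^2$ is totally negative and is not a square in $F_v$. With $L=F(s)$ and $T=L^\times/F^\times$, there is a map $P:H(F_v)\to X^v(\overline F_v)$ with the following properties.*

1. *$P(\gamma a)\gamma=P(a)$ for $\gamma\in H(F)$, and $P(a^{-1})s=P(a)$.*
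2. *An element of $\mathrm{Gal}(\overline F_v/F_v)$ fixes $P(a)$ if it fixes $\sqrt d$, and sends it to $P(a)c$ otherwise.*
3. *$P_0=P(1)$ is a CM point with field $L$, and its stabilizer in $G(\mathbb A^v)$ is $T(F)$. For a suitable identification $L=F(\sqrt d)$, the Artin symbol of an idele $t$ of $L$ sends $P_0$ to $P_0t$.*
4. *At each finite level, $P$ is $F_v$-analytic with discrete fibres. Its derivative is nonzero at non-CM points.*
5. *Some $P(a_*)$ lies in the Hecke orbit of $x$.*

*Proof in Case ∞.* Choose $s\in B^\times$ anticommuting with $c$. For $u\in k^\times$ we have $(us)^2=N(u)s^2$. As $\tau$ splits in $k$, we can arrange that $d$ is totally negative.

Take real coordinates in which $c$ acts by $\zeta\mapsto-\zeta$. The locus $c\zeta=\bar\zeta$ is then $i\mathbb R^\times$, and $H(\mathbb R)=\mathbb R^\times$ acts simply transitively on it. It contains a fixed point $\zeta_0$ of the antidiagonal matrix $s$. Put $P(a)=[a\zeta_0,1]$.

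Property 1 follows from $sas^{-1}=a^{-1}$. Property 2 is the formula for complex conjugation, and property 3 is the reciprocity law. Property 4 holds because the uniformization ramifies only at CM points. Property 5 follows from transitivity.

*Proof in Case p.* Choose $s$ anticommuting with $c$. After multiplying it by a power of $c$, we may assume that $d$ is a $p$-adic unit. Since $B'$ ramifies at $p$ and $\infty$, the number $d$ is negative and is a nonresidue mod $p$.

The covariant Dieudonné module $D$ of $\bar E$ is free of rank one over $\mathbb Z_p[c]$. By Serre–Tate and Grothendieck–Messing theory [Me], lifts of $\bar E$ to $\mathbb Z_p$ correspond to lines in $D$ lifting $cD/pD$. An endomorphism of $\bar E_{\overline{\mathbb F}_p}$ lifts to a map between two lifts over $W(\overline{\mathbb F}_p)$ exactly when it carries one line into the other. These lines form a torsor under $H^0=\mathbb Z_p[c]^\times/\mathbb Z_p^\times$.

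Frobenius conjugation negates both $s$ and $\sqrt d$. Hence $s/\sqrt d$ is a $\mathbb Z_p$-linear involution of $D$ anticommuting with $c$. It preserves $cD/pD$, so one of its two eigenlines, say $\mathrm{Fil}$, lifts $cD/pD$.

For $a\in H^0$, let $E_a$ be the lift with line $a\,\mathrm{Fil}$. Put $P(a)=(E_a,\eta)$ and $P(ca)=P(a)c$. This defines $P$ on $H(\mathbb Q_p)=H^0\times\{1,c\}$.

A $p$-unit $\gamma\in k^\times$ lifts to a prime-to-$p$ quasi-isogeny $E_a\to E_{\gamma a}$, and $s$ lifts to one $E_a\to E_{a^{-1}}$. This gives property 1. Frobenius acts on the prime-to-$p$ Tate module by $c$, which gives property 2. The curve $E_1$ has CM by an order of $L$ that is maximal at the inert prime $p$. So property 3 is the main theorem of complex multiplication.

The period map from the deformation disc to the space of lines is analytic, and it is étale by the Kodaira–Spencer isomorphism. The map from that disc to a modular curve of level prime to $p$ ramifies only at CM points. This gives property 4. Finally, $E$ is one of the $E_a$. ∎

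## 3. The reciprocity argument

**Proposition 6.** *In either case, there are a level $U$ and two points of $X_U$ in the image of the Hecke orbit of $x$ with the following property. For infinitely many primes $\mathfrak p$ inert in $L$, one of the two points is congruent, at a place above $\mathfrak p$, to a CM point with field $L$.*

### Step 1. The level

Let $\Sigma$ consist of $v$, the archimedean and dyadic places, and the primes at which $d$ or $\delta$ is not a unit.

For a prime $\mathfrak p\ne v$, let $\Omega_{\mathfrak p}$ be the maximal compact subgroup of $T(F_{\mathfrak p})$. It contains $s$, it is normalized by $c$, and $T(F_{\mathfrak p})/\Omega_{\mathfrak p}$ is torsion-free.

For $\mathfrak p\notin\Sigma$, let $U_{\mathfrak p}$ be the image of the unit group of $\mathcal O_{\mathfrak p}[c,s]\cong M_2(\mathcal O_{\mathfrak p})$. For the other primes $\mathfrak p\neq v$, let $U_{\mathfrak p}$ be any compact open subgroup containing the compact group $\langle\Omega_{\mathfrak p},c\rangle$. Put $U=\prod U_{\mathfrak p}$, $\Omega=\prod\Omega_{\mathfrak p}$ and $X_U=X^v/U$. Then
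$$c,s\in U,\qquad T(\mathbb A^v)\cap U=\Omega.$$
The group $T(F)\cap\Omega$ is finite, since $T$ is compact at $v$ and at infinity.

The torus $H$ is anisotropic, and it is compact at the archimedean places other than $v$. Hence
$$\mathcal C=H(F)\backslash\big(H(F_v)\times H(\mathbb A^v)\big)/\big(H(\mathbb A^v)\cap U\big)$$
is a compact group, locally isomorphic to $F_v$. Proposition 5 gives an analytic map with finite fibres
$$\iota:\mathcal C\to X_U(F_v),\qquad \iota(a_v,a^v)=P(a_v)\,a^vU.$$

Let $\mathfrak r\notin\Sigma$ be a prime that splits in $k$. A *prime element at $\mathfrak r$* is the class in $H(F_{\mathfrak r})\subset H(\mathbb A^v)$ of a uniformizer at one of the two primes of $k$ above $\mathfrak r$.

A prime element has infinite order in $\mathcal C$. Indeed, none of its positive powers lies in $U$, and an element of $H(F)$ that is trivial at $v$ is trivial. By Hecke's equidistribution theorem [La, Ch. XV], every nonempty open subset of $\mathcal C$ contains prime elements at infinitely many $\mathfrak r$.

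### Step 2. A function

Let $b$ be a prime element. The points $\iota(a_*b^m)$, for $m\in\mathbb Z$, come from the Hecke orbit of $x$. They determine infinitely many closed points $y_1,y_2,\dots$ of $X_U$.

Let $\overline X_U$ be the smooth completion of $X_U$. By Mordell–Weil, $\mathrm{Pic}(\overline X_U)/2$ is finite. After passing to a subsequence, there are rational functions $g_i$ over $F$ with
$$\mathrm{div}\,g_i=y_i-y_1+2Y_i,$$
where $Y_i$ avoids the cusps. Two of the $g_i$ have the same signs at all real cusps. Their quotient $g$ is **positive at every real cusp**, and
$$\mathrm{div}\,g=y+y'+2Y,\tag{1}$$
where $y\ne y'$ are among the $y_i$.

Define $\varphi(b)=(g(\iota(b)),d)_v$. This function is defined and locally constant outside a finite subset of $\mathcal C$. Near any $b\in\mathcal C$,
$$\varphi(b\exp u)=m_b\,(u,d)_v+\text{constant}\qquad(u\in F_v^\times\text{ small}),\tag{2}$$
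where $m_b\in\mathbb F_2$ is the parity of the order of $g\circ\iota$ at $b$. The symbol $(u,d)_v$ takes both values near $0$, so (2) determines $m_b$.

Put $\mathrm{sing}\,\varphi=\sum m_b[b]\in\mathbb F_2[\mathcal C]$. By (1) and property 4, its support is $\iota^{-1}(y\cup y')$. Thus $\mathrm{sing}\,\varphi\ne0$.

### Step 3. The Hecke translate

Let $S\supset\Sigma$ be any finite set of places. Enlarge it so that it contains the primes dividing $|T(F)\cap\Omega|$, and so that $\overline X_U$ has a smooth projective model over the $S$-integers on which $\mathrm{div}\,g$ has no vertical component. We shall find a prime $\mathfrak p\notin S$ as in Proposition 6.

Choose distinct primes $\mathfrak r_1,\dots,\mathfrak r_n\notin S$, all split in $k$, such that:

**(A)** There is $\alpha\in F^\times$ such that $\alpha d$ is a square at $v$ and $\tau$, $\alpha$ is a square at the other places of $S$, and $\alpha$ is a unit outside $S\cup\{\mathfrak r_1\}$.

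**(B)** The only classes in $F^\times/F^{\times2}$ that have even valuation outside $\Sigma$ and are squares at $\mathfrak r_1,\dots,\mathfrak r_n$ are $1$ and $\delta$.

For (A), Dirichlet's theorem for ray classes gives $\mathfrak r_1$ and such an $\alpha$, with valuation one at $\mathfrak r_1$. We must check that $\mathfrak r_1$ splits in $k$. Hilbert reciprocity gives
$$(\alpha,\delta)_{\mathfrak r_1}=\sum_{w\in\{v,\tau\}}(d,\delta)_w.$$
The algebra $B'=(d,\delta)$ splits at $\tau$ in Case ∞, and it ramifies at both $v$ and $\tau$ in Case p. In both cases the sum is zero, so $\delta$ is a square at $\mathfrak r_1$.

For (B), only finitely many classes have even valuation outside $\Sigma$. For each such class other than $1$ and $\delta$, Chebotarev's theorem gives a prime at which it is a nonsquare and $\delta$ is a square.

Let $a_i$ be a prime element at $\mathfrak r_i$, and put
$$\psi(b)=\sum_{\pm}\varphi\big(b\,a_1^{\pm1}\cdots a_n^{\pm1}\big),$$
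a sum of $2^n$ terms. Then $\psi$ has local expansions of the form (2), and
$$\mathrm{sing}\,\psi=\prod_{i=1}^n\big([a_i]+[a_i^{-1}]\big)\cdot\mathrm{sing}\,\varphi.$$
An element of $\mathbb F_2[\mathcal C]$ killed by $[a_i]+[a_i^{-1}]$ has finite support stable under $a_i^2$. As $a_i$ has infinite order, that element is zero. Hence $\mathrm{sing}\,\psi\ne0$, and so $\psi=1$ on a nonempty open set on which all its terms are defined.

Choose a prime element $a_0$ in this open set, at a prime $\mathfrak r_0\notin S\cup\{\mathfrak r_1,\dots,\mathfrak r_n\}$ of large norm. Put
$$a=a_0a_1\cdots a_n,\qquad z=P_0aU\in X_U(\overline{\mathbb Q}),\qquad M=F(z).$$
The point $z$ is a CM point with field $L$, and $g(z)\in M^\times$. By properties 2 and 3, the conjugates of $z$ over $F$ are the points $P_0taU$ with $t\in T(\mathbb A^v)$.

Let $\Omega_a=T(\mathbb A^v)\cap aUa^{-1}$. It agrees with $\Omega$ away from $\mathfrak r_0,\dots,\mathfrak r_n$. At $\mathfrak r_i$, take integral coordinates with $a_i=\mathrm{diag}(\varpi,1)$ and $s=\begin{pmatrix}0&1\\d&0\end{pmatrix}$. Then
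$$a_i^{-1}(\lambda+\mu s)a_i=\begin{pmatrix}\lambda&\mu/\varpi\\ \varpi d\mu&\lambda\end{pmatrix}.$$
So the component of $\Omega_a$ at $\mathfrak r_i$ consists of the classes of $1+\mu s$ with $\varpi\mid\mu$. These elements have square norms. They form a pro-$r_i$ group, where $r_i$ is the residue characteristic. The quotient of $\Omega_{\mathfrak r_i}$ by this group is cyclic, and $s$ is its element of order two.

### Step 4. The places in $S$

**Lemma 7.** *We have $\sqrt{\alpha d}\in M$. Hence $d$ is a square at every place of $M$ above $S\smallsetminus\{v,\tau\}$.*

*Proof.* The decomposition group at $v$ fixes $z=\iota(a)$ and $\sqrt{\alpha d}$, and it acts nontrivially on $L$. So it suffices to show that an element of $\mathrm{Gal}(\overline{\mathbb Q}/L)$ fixing $z$ also fixes $\sqrt\alpha$.

By property 3, such an element acts on $L^{\rm ab}$ as the Artin symbol of an idele $t$ with image in $T(F)\Omega_a$. Multiplying $t$ by an element of $L^\times$, we may assume that its image lies in $\Omega_a$. Its action on $\sqrt\alpha$ is given by $\sum_w(Nt_w,\alpha)_w$, summed over the places of $F$. Every term vanishes:

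- at $v$ and $\tau$, because $\alpha$ equals $d$ up to squares;
- at the other places of $S$, because $\alpha$ is a square;
- at $\mathfrak r_1$, because $Nt_w$ is a square;
- elsewhere, because $w$ is odd and both entries have even valuation. ∎

When $B=M_2(\mathbb Q)$, call a point $[\zeta,h]$ *rectangular* if there is $c'\in\mathrm{GL}_2(\mathbb Q)$ with
$$c'^2=1,\qquad c'\zeta=\bar\zeta,\qquad h^{-1}c'h\in U.$$
In Case p, read $U\times\mathrm{PGL}_2(\mathbb Z_p)$ for $U$ here. Call a conjugate of $z$ rectangular if it is the image of a rectangular point $P_0ta$.

**Lemma 8.** *The $2^n$ points $\iota(a_0a_1^{\pm1}\cdots a_n^{\pm1})$ are distinct conjugates of $z$. Any other $F_v$-rational conjugate is rectangular, and occurs only if $B=M_2(\mathbb Q)$. In Case p, every real conjugate of $z$ is rectangular.*

*Proof.* We have $ctaU=t^{-1}aU$. By properties 2 and 3, the point $P_0taU$ is therefore $F_v$-rational exactly when $\gamma t^2\in\Omega_a$ for some $\gamma\in T(F)$. In that case the square class $N\gamma$ has even valuation outside $\Sigma$ and is a square at every $\mathfrak r_i$. By (B), it is $1$ or $\delta$.

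Suppose $N\gamma=1$. By Hilbert 90, $\gamma=\gamma_1^2$ with $\gamma_1\in T(F)$. Replacing $t$ by $\gamma_1t$, we may assume $t^2\in\Omega_a$. The 2-torsion of $T(\mathbb A^v)/\Omega_a$ consists of the elements $s_I$, for $I\subset\{0,\dots,n\}$, where $s_I$ equals $s$ at $\mathfrak r_i$ for $i\in I$ and equals $1$ elsewhere. The point $P_0s_IaU$ is obtained from $\iota(a)$ by inverting the $a_i$ with $i\in I$.

If $I=\{0,\dots,n\}$, then $s_I\in s\Omega_a$. Conversely, suppose that $s_I\in\gamma'\Omega_a$ with $\gamma'\in T(F)$, and that some $i$ is not in $I$. Then $\gamma'$ lies in $T(F)\cap\Omega$ and in a pro-$r_i$ group. So $\gamma'=1$, and $I$ is empty. Thus two subsets give the same point exactly when they are equal or complementary. We obtain exactly the $2^n$ stated points.

Suppose $N\gamma=\delta$. Then $\delta$ is totally positive and $B'=(d,\delta)$ is split. So we are in Case ∞ with $B=M_2(\mathbb Q)$. The element $c'=\gamma^{-1}c$ can be scaled so that $c'^2=1$. It satisfies $c'\zeta_0=\bar\zeta_0$ and $c'taU=taU$, so the point is rectangular.

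Finally, in Case p, suppose that $P_0ta=[\zeta,h]$ has real image in $X_U$. Complex conjugation sends it to $P_0tau$ for some $u\in U$. Hence there is $c'\in G(\mathbb Q)$ with $c'\zeta=\bar\zeta$ and $h^{-1}c'h\in\{u^{-1}\}\times\mathrm{PGL}_2(\mathbb Z_p)$. As in Section 2, $c'^2$ is a positive rational number.

Complex conjugation is nontrivial on $L$. So properties 2 and 3 show that $u=a^{-1}t'ac$ for some $t'\in T(\mathbb A^v)$, and necessarily $t'\in\Omega_a$. Away from $p$, the square class of $c'^2$ is therefore $N(t')\delta$. By (B), $c'^2$ is $1$ or $\delta$ up to squares. Since $\delta<0$, the point is rectangular. ∎

**Lemma 9.** *If $B=M_2(\mathbb Q)$ and $r_0$ is large enough, then $g>0$ at every rectangular conjugate of $z$.*

*Proof.* All constants below are independent of $r_0$. Let $\mathbb C/\Lambda$ be the elliptic curve attached to a rectangular point $P_0ta$. For large $r_0$, its endomorphism ring has discriminant $\Delta r_0^2$, with $\Delta$ fixed.

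The element $c'$ is an antilinear involution of $\mathbb C$. The matrix $h^{-1}c'h$ has determinant $-1$, so it lies in a fixed compact subset of $\mathrm{GL}_2(\mathbb A_f)$. Thus $N_0c'\Lambda\subset\Lambda$ for a fixed integer $N_0$. The sum of the two eigenlattices of $c'$ therefore has bounded index in $\Lambda$.

This sum is homothetic to $\mathbb Z+i\rho\mathbb Z$, where $\rho^2=m/m'$ with $m,m'$ coprime positive integers. Its endomorphism ring has discriminant $-4mm'$. For large $r_0$ we get $r_0^2\mid mm'$ and $mm'\ll r_0^2$. Hence $\max(\rho,1/\rho)\gg r_0$.

So $j(\Lambda)\to\infty$ uniformly as $r_0\to\infty$, and the rectangular conjugates approach the cusps. Being real, they approach real cusps, where $g$ is positive. ∎

### Step 5. Conclusion

Hilbert reciprocity in $M$ says
$$\sum_w(g(z),d)_w=0.$$

By Lemma 7, the places above $S\smallsetminus\{v,\tau\}$ contribute $0$. In Case p, the archimedean places contribute $0$ by Lemmas 8 and 9.

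By property 2, a place above $v$ has completion $F_v(\sqrt d)$ or $F_v$. Places of the first kind contribute $0$. Places of the second kind correspond to the $F_v$-rational conjugates of $z$. By Lemmas 8 and 9, their total contribution is $\psi(a_0)=1$.

Hence $(g(z),d)_w=1$ for some place $w$ above a prime $\mathfrak p\notin S$. Since $w$ is odd and $d$ is a unit there, $\mathfrak p$ is inert in $L$ and $\mathrm{ord}_w\,g(z)$ is odd.

By (1) and the choice of $S$, the point $z$ meets the closure of $y$ or $y'$ at $w$. Fix a geometric point of each of $y$ and $y'$ in the image of the Hecke orbit of $x$. Applying an element of $\mathrm{Gal}(\overline{\mathbb Q}/F)$, we find that one of these two points is congruent to a conjugate of $z$ at a place above $\mathfrak p$. The two points do not depend on $S$. This proves Proposition 6. ∎

## 4. Proofs of the infinitude results

A finite surjective map of smooth projective curves extends, outside finitely many primes, to a finite flat map of models. At the remaining places, congruences lift: if the image of a point is congruent to $Q$, then the point is congruent to a preimage of $Q$.

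**Proof of Theorem 1.** By Proposition 6, the conclusion holds at level $U$ for $xh$, for some $h\in G(\mathbb A_f)$. Given a level $U'$, put $U''=U'\cap hUh^{-1}$. Lift the congruences along the map $X_{U''}\to X_U$ induced by $h$, and then project to $X_{U'}$. These maps preserve CM fields. ∎

**Proof of Theorem 3.** The same argument in Case p shows that, at infinitely many places, $j(E)$ is congruent to a CM invariant whose CM field is inert at the residue characteristic. By Deuring's criterion these places are supersingular.

For the density statement, take one prime of $K$ above each completely split $p\ge5$. There is a supersingular invariant in $\mathbb F_p$, and it is attained by $p-1$ pairs $(a,b)\in\mathbb F_p^2$. By the Chinese remainder theorem, the pairs to which the theorem does not apply have upper density, in expanding boxes, at most
$$\prod_{p\ \mathrm{split}}\Big(1-\frac{p-1}{p^2}\Big)=0.\qquad ∎$$

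**Proof of Corollary 2.** Let $\mathbf M$ be the Mumford–Tate group of $A$. Its adjoint group has no $\mathbb Q$-factor that is compact over $\mathbb R$, and its domain has dimension one. So $\mathbf M^{\rm ad}=\mathrm{Res}_{F/\mathbb Q}G$, with $G$ as in Section 1.

The variety $A$ is the fibre, at an algebraic point, of the abelian scheme over a connected Shimura curve for $\mathbf M$ of neat level. This curve maps finitely, over $\overline{\mathbb Q}$, onto a component of some $X_U$. The point of $A$ maps to the image of a point $x=[\zeta,1]$.

Composing complex conjugation with an isogeny gives an automorphism of $H_1(A,\mathbb Q)$ that reverses the complex structure. It therefore normalizes $\mathbf M$. The induced automorphism of $\mathrm{Res}_{F/\mathbb Q}G$ preserves the unique noncompact factor, so it acts trivially on $F$. Every automorphism of $G$ over $F$ is inner. We obtain $c\in G(F)$ with $c\zeta=\bar\zeta$, and Theorem 1 applies.

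Lifting the congruences, we find infinitely many places at which $A$ has the same reduction as a CM fibre $A'$ whose associated quadratic extension $L/F$ is inert there. Let $\mu$ be the Hodge cocharacter of $A'$. Its adjoint image is defined over $L$ and is inverted by the nontrivial element of $\mathrm{Gal}(L/F)$.

By the Shimura–Taniyama formula, the Newton cocharacter is the average of $\mu$ over the decomposition group. This average is trivial in $\mathbf M^{\rm ad}$. So the Newton cocharacter is central, which means that the reduction is basic. If the Hodge group is semisimple, the connected centre of $\mathbf M$ consists of scalars, and all slopes equal $1/2$.

The listed examples satisfy these hypotheses unless they have CM. For CM members of these families, the same formula gives supersingular reduction at almost all inert primes. ∎

## 5. Proof of Theorem 4

The CM case follows from Deuring's criterion, so assume that $j=j(E)$ is not a CM invariant. We use the Hecke translates $j(if)$ of $j(i)$.

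Let $N$ be a positive multiple of $6$, of the bad primes of $E$, and of the numerators and denominators of $j$ and $j-1728$. Fix a prime $\ell_0\equiv-1\pmod{8N}$. Write $\omega(f)$ for the number of prime factors of $f$.

### Witnesses

Let $f$ be odd, squarefree and divisible by $\ell_0$, with $\omega(f)\ge2$. Let $H_f$ be the minimal polynomial of $j(if)$, and put $M=\mathbb Q(j(if))$. Genus theory for the discriminant $-4f^2$ (see [Co]) gives two facts:

- $\sqrt\ell\in M$ for every prime $\ell\mid f$.
- $H_f$ has $2^{\omega(f)}$ real roots. They are $j(i\rho)$ and $j((1+i\rho)/2)$, where $\rho=f_2/f_1>1$ and $f=f_1f_2$.

For $\rho\ge1$, the function $j(i\rho)$ increases from $1728$ to $\infty$, and $j((1+i\rho)/2)$ decreases from $1728$ to $-\infty$. So $j$ is a value of one of these functions at some $\rho_0>1$. In either case, the number of real roots exceeding $j$ has the parity of
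$$\#\{f=f_1f_2:\ 1<f_2/f_1<\rho_0\}.$$
This count equals one if $f=mq$, where $q$ is a prime with
$$\max(1,\rho_0/9)\,m<q<\rho_0m.\tag{3}$$
Indeed, the ratios exceeding $1$ are $q/m$ and ratios at least $9q/m$.

Call a prime $p$ a *witness* for $f$ if $(j-j(if),-1)_w=1$ for some place $w\mid p$ of $M$. By Hilbert reciprocity, every $f=mq$ satisfying (3) has a witness.

For a witness, $i\notin M_w$. So for each prime $\ell\mid f$, the number $-\ell$ is not a square in $\mathbb Q_p$. Taking $\ell=\ell_0$ shows that $p\nmid N$. Then $p\equiv3\pmod4$, and $\mathrm{ord}_w(j-j(if))$ is odd, hence positive. Therefore
$$p\text{ is supersingular for }E,\qquad \Big(\frac{\ell}{p}\Big)\ne-1\text{ for all primes }\ell\mid f.\tag{4}$$
Moreover, $p$ divides the numerator of $H_f(j)$. As $H_f$ has degree at most $f^2$ and roots of size $O(e^{2\pi f})$,
$$\log p\ll_Ef^3.\tag{5}$$

The next lemma adapts the idea in [Ch, §5] that one place can serve few translates, because a binary lattice of large discriminant represents few integers.

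**Lemma 10.** *Let $m$ be odd, squarefree and divisible by $\ell_0$, and let $p\nmid m$. Then $p$ is a witness for $mq$ for at most $O\big(2^{\omega(m)}(1+Q/\sqrt p)\big)$ primes $q\le Q$ with $q\nmid 2m$.*

*Proof.* Discard $q=p$, and assume that at least two primes $q$ remain. Let $f=mq$ for one of them. The prime $p$ is unramified in the ring class field $M(i)$, with Frobenius of order two. Since $i\notin M_w$, we get $M_w=\mathbb Q_p$.

As $j\not\equiv0,1728\pmod p$, there is a curve over $\mathbb Z_p$ with invariant $j(if)$ that reduces to $\bar E=E\bmod p$. Its endomorphism $if$ reduces to a geometric endomorphism $s$ of $\bar E$, of degree $f^2$. Galois conjugation negates $if$, so $s$ anticommutes with the Frobenius $\pi$. Also, $s$ is not divisible by any prime, because $if$ is primitive in $\mathbb Z[if]$ and $p\nmid f$.

Let $\Lambda$ be the lattice of geometric endomorphisms anticommuting with $\pi$. Let $\mathcal O$ be the maximal order of $\mathbb Q(\pi)=\mathbb Q(\sqrt{-p})$. Then $\mathcal L=\mathcal O\Lambda$ is an invertible $\mathcal O$-module, and $2\mathcal L\subset\Lambda$. Let $\nu\in\frac14\mathbb Z$ be the greatest common divisor of the degrees on $\mathcal L$.

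Write $\mathcal Os=\mathfrak a\mathcal L$. The integral ideal $\mathfrak a$ has class $[\mathcal L]^{-1}$ and norm $m^2q^2/\nu$. It is not divisible by any odd rational prime. Since two values of $q$ occur, the odd part of $\nu$ divides $m^2$. Hence
$$\mathfrak a=\mathfrak b\mathfrak q^2,\qquad N\mathfrak q=q,\qquad N\mathfrak b=m^2/\nu,$$
and $N\mathfrak b$ divides $4m^2$. There are at most $3\cdot2^{\omega(m)}$ possibilities for $\mathfrak b$. The class number of $\mathcal O$ is odd, so $\mathfrak b$ determines the class of $\mathfrak q$.

Thus $q$ is primitively represented by one of at most $3\cdot2^{\omega(m)}$ forms of discriminant $-p$. Each form has $O(1+Q/\sqrt p)$ primitive vectors of value at most $Q$. Indeed, either there are at most two, or the ellipse contains independent lattice vectors and its number of lattice points is bounded by a constant times its area. ∎

### Removing the small primes

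**Lemma 11.** *Let $P$ be large, let $2\le n\le P$, and let $\mathcal P$ be a set of at most $n$ odd primes up to $P$. There is a product $m_1$ of distinct primes $\equiv1\pmod 4$ such that each $p\in\mathcal P$ has $(\ell/p)=-1$ for some prime $\ell\mid m_1$, and*
$$\omega(m_1)\ll\log n,\qquad\log m_1\ll\log P\,(\log_2P)^2.$$
*The implied constants are absolute.*

*Proof.* We claim that for any $n'\ge1$ odd primes up to $P$, some prime $\ell\equiv1\pmod4$ is a nonresidue for $\gg n'$ of them and satisfies
$$\log\ell\ll\frac{\log P\,\log_2P}{\log(2n')}.$$
Applying the claim repeatedly exhausts $\mathcal P$ in $O(\log n)$ steps. At the $i$-th step from the end, $\log(2n')\gg i$. Summing over the steps gives the lemma.

To prove the claim, let $\mathcal Q$ be a set of $R\ge4$ primes $\equiv1\pmod 4$. Call $p$ *exceptional* if $|\sum_{\ell\in\mathcal Q}(\ell/p)|\ge R/4$. Any other $p$ has at least $R/4$ nonresidues in $\mathcal Q$. So if at most $n'/2$ of our primes are exceptional, some $\ell\in\mathcal Q$ is a nonresidue for at least $n'/8$ of them.

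Suppose first that $n'\ge2(\log P)^2$. Put
$$t=\left\lfloor\frac{\log(n'/2)}{2\log_2P}\right\rfloor,\qquad y=P^{2/t}\ge(\log P)^4.$$
Let $\mathcal Q$ consist of all primes $\equiv1\pmod4$ up to $y$, so that $R\ge y/(3\log y)$. The multiplicative large sieve, applied to the $t$-th power of the character sum, gives
$$\sum_{2<p\le P}\Big|\sum_{\ell\in\mathcal Q}\Big(\frac\ell p\Big)\Big|^{2t}\le(P^2+y^t)\,t!\,R^t.$$
The number of exceptional primes is therefore at most
$$2(16ty/R)^t\le2(96\log P)^t\le(\log P)^{2t}\le n'/2.$$
This proves the claim in this range.

If $n'<2(\log P)^2$, it suffices to find $\ell\le P^{O(1)}$. Let $\mathcal Q$ consist of the primes $\equiv1\pmod4$ in $(P^2,P^4]$. We use the Bombieri–Davenport inequality [Bo, Théorème 8]: if $b_l$ is supported on integers $l\le Z$ with no prime factor up to $V$, then
$$\sum_{q\le V}\log(V/q)\sum_{\substack{\chi\bmod q\\ \text{primitive}}}\Big|\sum_l b_l\chi(l)\Big|^2\ll(Z+V^2)\sum_l|b_l|^2.$$
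With $V=P^2$ and $Z=P^4$, the number of exceptional primes is $\ll P^4/(R\log P)\ll1$. This proves the claim unless $n'$ is bounded. For bounded $n'$, apply Linnik's theorem to one of the primes. ∎

### End of the proof

Let $\mathcal K$ be the set of the first $n$ supersingular primes of $E$, with $n$ large. Put $P=n^A$, where $A\ge2$ is chosen below. Apply Lemma 11 to
$$\mathcal P=\{\ell_0\}\cup\{p\in\mathcal K:\ 2<p\le P\}.$$
Choose a prime $\ell_1\equiv1\pmod 4$ in $[P,2P]$ not dividing $m_1$, and put $m=\ell_0\ell_1m_1$.

We have $\omega(m)\ll\log n$, with a constant independent of $A$. So we can fix an absolute $A$ such that $\sqrt P\ge n^22^{\omega(m)}$. Also $m\ge P$ and
$$\log m\ll\log n\,(\log_2n)^2.$$

There are $\gg_Em/\log m$ primes $q$ satisfying (3), and each $mq$ has a witness $p$. By (4), $p\notin\mathcal P$. Since $p\equiv3\pmod4$ and $p\ne\ell_0$, we have $p\nmid m$.

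A witness in $\mathcal K$ therefore exceeds $P$. By Lemma 10, the number of $q$ having a witness in $\mathcal K$ is
$$\ll_E\ n\,2^{\omega(m)}\,m/\sqrt P\ \le\ m/n=o(m/\log m).$$
So some witness lies outside $\mathcal K$. By (4) and (5), for $n\ge n_0(E)$ the next supersingular prime $p_{n+1}$ satisfies
$$\log_2p_{n+1}\le C\log n\,(\log_2n)^2,$$
with $C$ absolute.

Take $n=\pi_E(x)$, so that $x<p_{n+1}$. If $n\ge\log x$, there is nothing to prove. Otherwise $\log_2n\le\log_3x$, and hence
$$\log n\ge\frac{\log_2x}{C(\log_3x)^2}.\qquad ∎$$
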